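\documentclass[leqno,11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\newtheorem{introlemma}[introthm]{Lemma}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{introdef}[introthm]{Definition}
\newtheorem{introquestion}[introthm]{Question}
\newtheorem{construction}[thm]{Construction}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\on}{\operatorname}

\begin{document}

\title{Robust Non-Convexity Without Blenders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of Chaidez's theorem that every contact manifold of dimension at least five contains a closed hypersurface that is not a $C^2$-limit of convex hypersurfaces. Our hypersurface is not even a $C^1$-limit, which disproves the conjectured $C^1$-genericity of convexity. It comes from lifting an explicit flow on the figure-eight knot complement to the cosphere bundle, and its robustness follows from the Brouwer fixed point theorem.
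\end{abstract}

\maketitle

\section{Introduction} \label{sec:introduction}

One calls a hypersurface in a contact manifold \emph{convex} when some contact vector field crosses it transversely. Such hypersurfaces allow one to cut and glue contact manifolds, and much of their usefulness comes from two approximation theorems.

\begin{introthm}[Giroux \cite{Gi}] In a contact $3$-manifold, convex surfaces are $C^\infty$-dense among closed oriented surfaces.
\end{introthm}

\begin{introthm}[Honda-Huang \cite{HH}, see also \cite{EP}] \label{thm:honda_huang} In a cooriented contact manifold of any dimension, convex hypersurfaces are $C^0$-dense among closed oriented hypersurfaces.
\end{introthm}

Answering a question of Honda-Huang, Chaidez \cite{Ch} proved that $C^2$-density fails in every contact manifold of dimension at least five. His proof builds a contact version of the Bonatti-D\'iaz blender \cite{BD}, uses it to produce robustly mixing contactomorphisms, and embeds their suspensions by means of a theorem of Sullivan and an h-principle. A second proof follows from the stronger theorem of Chaidez-Huang \cite{CH}, who obtain blenders from the unfolding theory of Li-Turaev \cite{LT}. Both arguments need $C^1$-control of the characteristic flow, and hence $C^2$-control of the hypersurface. In the $C^1$-topology, convexity was conjectured to be generic \cite[\S 1.5]{Ch}.

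Here we give an elementary proof of Chaidez's theorem, which also disproves that conjecture. All hypersurfaces and Hamiltonians in this paper are smooth.

\begin{introthm}[Main Theorem] \label{thm:main} Let $n \ge 2$. Standard contact $\R^{2n+1}$, and every other contact manifold of dimension $2n+1$, contains a closed hypersurface $\Sigma$ such that no hypersurface sufficiently $C^1$-close to $\Sigma$ is convex. In particular, $\Sigma$ is not a $C^2$-limit of convex hypersurfaces.
\end{introthm}

Thus $C^0$ cannot be replaced by $C^1$ in Theorem \ref{thm:honda_huang}. The proof uses no blenders, cone fields, invariant manifold theorems or h-principles. Beyond basic differential and contact topology, it needs only the classical fibration of the figure-eight knot complement (Theorem \ref{thm:figure_eight}).

\subsection{Retrograde Orbits} We begin with the obstruction to convexity. Let $Y$ be a manifold with a contact form $\alpha$ and Reeb vector field $R$. Contact vector fields correspond bijectively to functions $H:Y \to \R$ \cite[\S 2.3]{Ge}, and the vector field $X_H$ of $H$ satisfies
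\begin{equation} \label{eq:hamiltonian}
\alpha(X_H) = H, \qquad \iota_{X_H}d\alpha = (RH)\,\alpha - dH, \qquad \mathcal{L}_{X_H}\alpha = (RH)\,\alpha.
\end{equation}
We write $\Phi^H_t$ for its flow. Both $X_H$ and the expansion rate $RH$ depend linearly on the $1$-jet of $H$, so they vary continuously in $C^0$ as $H$ varies in $C^1$. By \eqref{eq:hamiltonian}, the antisymmetry of $d\alpha(X_H,X_K)$ amounts to the identity
\begin{equation} \label{eq:bracket}
X_HK + X_KH = K \cdot RH + H \cdot RK.
\end{equation}
In particular $X_HH = H \cdot RH$, so the flow preserves $H^{-1}(0)$. When $0$ is a regular value, $X_H$ directs the characteristic foliation of this hypersurface.

\begin{introdef}[Retrograde Orbit] A \emph{retrograde orbit} of $H$ is an orbit $\gamma:\R \to H^{-1}(0)$ of $X_H$ with
\[
RH(\gamma(t)) < 0 \ \text{ for } t \ll 0 \qquad\text{and}\qquad RH(\gamma(t)) > 0 \ \text{ for } t \gg 0.
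\]
\end{introdef}

\noindent The next lemma is a form of Giroux's obstruction by retrograde connections; compare \cite{Gi,HH,Br,CH}.

\begin{introlemma}[Obstruction] \label{lem:obstruction} If $\Sigma = H^{-1}(0)$ is a compact regular level set and $H$ has a retrograde orbit $\gamma$, then $\Sigma$ is not convex.
\end{introlemma}

\begin{proof} Suppose that $X_K$ is transverse to $\Sigma$. After multiplying $K$ by a constant, we have $X_KH \ge 1$ on the component of $\Sigma$ containing $\gamma$. By \eqref{eq:bracket}, the bounded function $k = K \circ \gamma$ satisfies
\[
k' \le (RH \circ \gamma) \cdot k - 1.
\]
In particular, $k' < 0$ at every zero of $k$. If $k(0) \le 0$, it follows that $k \le 0$ on $[0,\infty)$, and so $k' \le -1$ for $t \gg 0$. If $k(0) > 0$, it follows that $k > 0$ on $(-\infty,0]$, and so $k' \le -1$ for $t \ll 0$. In both cases $k$ is unbounded, a contradiction.
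\end{proof}

\subsection{Traps} To keep a retrograde orbit under perturbation, we confine each of its ends to a region of the following kind.

\begin{introdef}[Trap] \label{def:trap} A \emph{trap} $(O,\rho,y)$ for $H$ consists of an open set $O \subset Y$ and smooth maps $\rho:O \to \R$ and $y = (y_1,\dots,y_m):O \to \R^m$ such that the \emph{core}
\[
S = \{H = 0, \ y = 0, \ \rho \le 0\} \subset O
\]
is compact and the following conditions hold.
\begin{enumerate}[label=(\alph*)]
\item $RH > 0$ on $S$.
\item $X_Hy_i = \mu_i y_i$ on $O$, for smooth functions $\mu_i$ that are positive on $S$.
\item $X_H\rho < 0$ on $S \cap \{\rho = 0\}$.
\end{enumerate}
\end{introdef}

\noindent The core is forward invariant, and nearby orbits move away from it in the $y$-directions. Replacing $H$ by $-H$ reverses time and the sign of $RH$, so a trap for $-H$ holds backward orbits in $\{RH < 0\}$.

\begin{introdef}[Transverse Connection] \label{def:connection} Let $Y$ be closed. A \emph{transverse connection} for $H$ consists of traps $(O_\pm,\rho_\pm,y_\pm)$ for $\pm H$ with cores $S_\pm$, a point $a$ and a time $T > 0$ such that
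\[
a \in S_- \cap \{\rho_- < 0\}, \qquad \Phi^H_T(a) \in S_+ \cap \{\rho_+ < 0\},
\]
and the map $F = (H, \, y_-, \, y_+ \circ \Phi^H_T)$ is a submersion at $a$.
\end{introdef}

\begin{introthm}[Persistence, Section \ref{sec:persistence}] \label{thm:persistence} If $Y$ is closed and $H$ has a transverse connection, then every function sufficiently $C^1$-close to $H$ has a retrograde orbit.
\end{introthm}

\subsection{The Example} It remains to find one transverse connection.

\begin{introthm}[Existence, Section \ref{sec:construction}] \label{thm:existence} For $n \ge 2$, the standard contact sphere $S^{2n+1}$ carries a contact form and a function $H$ with a transverse connection.
\end{introthm}

The idea is to lift a flow on an open subset of $\R^{n+1}$ to the cosphere bundle. The flow has a trapping region $P$ with a codimension one invariant foliation whose leaves are pushed apart. The conormal directions of the leaves form the core $S_+$. Outside $P$ we place a saddle, and the conormal directions of its local unstable manifold form the core $S_-$. A quadratic tangency between the unstable manifold and a leaf then lifts to a transverse connection.

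For $n = 2$ the robustness is easy to picture. Near $S_+$, the hypersurface is $P \times [-1,1]$. Orbits enter through $\partial P \times [-1,1]$ and leave only through the two disjoint faces $P \times \{\pm 1\}$. The orbits coming from $S_-$ sweep out a set containing an arc from one face to the other, and by connectedness some point of this arc never leaves.

\subsection{Non-Convex Hypersurfaces} We now deduce the main theorem from these statements.

\begin{proof}[Proof of Theorem \ref{thm:main}] By Theorems \ref{thm:persistence} and \ref{thm:existence}, there is a non-empty $C^1$-open set $\mathcal{U}$ of functions on $S^{2n+1}$, each with a retrograde orbit. By Sard's theorem, adding a suitable small constant to a member of $\mathcal{U}$ gives a function $H \in \mathcal{U}$ with $0$ as a regular value. Then $\Sigma = H^{-1}(0)$ is a non-empty closed hypersurface.

Choose a tubular neighborhood $\Sigma \times (-\epsilon,\epsilon)$ on which $H(q,\tau) = \tau$, and a cutoff function $\chi$ with compact support in $(-\epsilon,\epsilon)$ that equals $1$ near $0$. A hypersurface $\Sigma'$ that is $C^1$-close to $\Sigma$ is the graph of a $C^1$-small function $h:\Sigma \to \R$. Set
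\[
G(q,\tau) = \tau - \chi(\tau)h(q) \ \text{ on }\Sigma \times (-\epsilon,\epsilon) \qquad\text{and}\qquad G = H \ \text{ elsewhere}.
\]
If $h$ is small enough in $C^1$, then $G \in \mathcal{U}$, $\partial_\tau G > 0$, and $\Sigma'$ is the regular level set $G^{-1}(0)$. By Lemma \ref{lem:obstruction}, $\Sigma'$ is not convex.

Convexity depends only on a neighborhood of the hypersurface, since a contact Hamiltonian can be cut off. Removing a point of $S^{2n+1} \setminus \Sigma$ places the example in standard contact $\R^{2n+1}$ \cite[Prop.\ 2.1.8]{Ge}. A contact dilation then moves it into a Darboux chart of any contact manifold of that dimension.
\end{proof}

\subsection{Earlier Work And A Question} Several ideas above are borrowed. The region $P$ contains a suspension of Smale's derived-from-Anosov (DA) attractor \cite{Sm2}. This flow on the figure-eight knot complement appears in Franks-Williams \cite{FW} and Birman-Williams \cite{BW}. Tangencies between a stable foliation and the unstable manifold of a saddle are the mechanism by which Smale \cite{Sm1} and Williams \cite{Wi} showed that structural stability is not dense. Detecting a failure of transversality through the dynamics of covectors is in the spirit of Ma\~n\'e \cite{Ma}. Simon \cite{Si} and Asaoka \cite{As} obtained robust intersections by adding a normal direction to a surface attractor, and $S_+$ replaces a blender in the same way.

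On the symplectic side, a neighborhood of $S_+$ in the hypersurface is a punctured version of the Liouville domains built from Anosov systems by Mitsumatsu \cite{Mi}; see also Huang \cite{Hu} and, for flows with boundary, Hozoori \cite{Ho}. The persistence of traps is an instance of the Wa\.zewski-Conley principle \cite{Co}, and we prove it with an integral formula familiar from the Hartman-Grobman theorem \cite{Pu}. Our contribution is to realize this dynamics in the standard contact sphere by a cosphere lift, and to observe that the resulting obstruction needs only $C^1$-control of the hypersurface.

We do not recover the robustly mixing contactomorphisms of \cite{Ch}, nor the theorem of \cite{CH} that $C^2$-robust non-convexity can be achieved by a $C^0$-small isotopy. The latter suggests a question.

\begin{introquestion} In dimension at least five, can every closed oriented hypersurface be moved by a $C^0$-small isotopy to one that is not a $C^1$-limit of convex hypersurfaces?
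\end{introquestion}

\subsection*{Outline} Section \ref{sec:persistence} proves Theorem \ref{thm:persistence}, and Section \ref{sec:construction} proves Theorem \ref{thm:existence}. The two sections are independent.

\section{Persistence Of Retrograde Orbits} \label{sec:persistence}

In this section, $Y$ is a closed manifold with a contact form. We show that a trap survives a $C^1$-small change of Hamiltonian once $y$ is corrected by a small continuous map. We then apply Brouwer's theorem.

\begin{lemma}[Traps Persist] \label{lem:traps_persist} Let $(O,\rho,y)$ be a trap for $H$. There is a compact neighborhood $N \subset O$ of its core and, for every $G$ sufficiently $C^1$-close to $H$, a continuous map $y^G:N \to \R^m$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item $y^G \to y$ uniformly on $N$ as $G \to H$ in $C^1$.
\item The set $S^G = \{G = 0, \ y^G = 0, \ \rho \le 0\} \subset N$ is forward invariant under $\Phi^G$, and $RG > 0$ on it.
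\end{enumerate}
\end{lemma}

\begin{proof} Choose $N$ so small that $RH$ and all $\mu_i$ are positive on $N$, and $X_H\rho < 0$ on $N \cap \{\rho = 0\}$. After changing $y_i$ and $\mu_i$ outside a neighborhood of $N$, we may regard them as smooth functions on $Y$ with $\mu_i \ge c$ for a constant $c > 0$. Let $e_i = (X_G - X_H)y_i$. Then $e_i \to 0$ uniformly as $G \to H$ in $C^1$, and
\begin{equation} \label{eq:error}
X_Gy_i = \mu_iy_i + e_i \qquad\text{on }N.
\end{equation}

\noindent{\bf Step 1: Correcting $y$.} Define $y^G_i = y_i + \psi_i$, where
\[
\psi_i(q) = \int_0^\infty \exp\Big(-\int_0^t \mu_i(\Phi^G_s(q))\,ds\Big) \, e_i(\Phi^G_t(q))\,dt.
\]
The integral converges uniformly, so $\psi_i$ is continuous and $|\psi_i| \le c^{-1}\max|e_i|$. This proves (a). Along an orbit $\gamma$ of $X_G$ we have
\[
\psi_i(\gamma(\tau)) = \int_\tau^\infty \exp\Big(-\int_\tau^t \mu_i(\gamma(s))\,ds\Big) \, e_i(\gamma(t))\,dt,
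\]
whose $\tau$-derivative is $(\mu_i\psi_i - e_i)(\gamma(\tau))$. Adding \eqref{eq:error}, we find that
\begin{equation} \label{eq:corrected}
(y^G_i \circ \gamma)' = (\mu_i \circ \gamma) \cdot (y^G_i \circ \gamma) \qquad\text{while $\gamma$ lies in $N$}.
\end{equation}

\noindent{\bf Step 2: Invariance.} The map $(H,y)$ has no zero on the compact set $\partial N \cap \{\rho \le 0\}$, because the core lies in $\on{int} N$. So for $G$ sufficiently $C^1$-close to $H$,
\[
S^G \subset \on{int} N, \qquad RG > 0 \ \text{ on }N, \qquad X_G\rho < 0 \ \text{ on }N \cap \{\rho = 0\}.
\]
An orbit of $X_G$ starting in $S^G$ thus stays in $N \cap \{\rho \le 0\}$ for a short positive time. During that time $G$ remains zero by \eqref{eq:bracket}, and $y^G$ remains zero by \eqref{eq:corrected}, so the orbit stays in $S^G$. Since $S^G$ is closed, the orbit stays there for all positive time.
\end{proof}

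\begin{proof}[Proof of Theorem \ref{thm:persistence}] Apply Lemma \ref{lem:traps_persist} to the traps for $\pm H$ and the perturbations $\pm G$. This gives neighborhoods $N_\pm$ and maps $y^G_\pm$. The map $F$ of Definition \ref{def:connection} vanishes at $a$ and is a submersion there. Hence there are a closed ball $B$ about the origin in the target of $F$ and a smooth map $\sigma:B \to Y$ with $F \circ \sigma = \on{Id}$, such that
\[
\sigma(B) \subset \on{int} N_- \cap \{\rho_- < 0\} \qquad\text{and}\qquad \Phi^H_T(\sigma(B)) \subset \on{int} N_+ \cap \{\rho_+ < 0\}.
\]
As $G \to H$ in $C^1$, we have $X_G \to X_H$ uniformly. Gr\"onwall's inequality, which uses only the Lipschitz constant of the fixed field $X_H$, gives $\Phi^G_T \to \Phi^H_T$ uniformly. So the second inclusion also holds for $\Phi^G_T$ when $G$ is close to $H$, and the continuous map
\[
f_G = (G, \, y^G_-, \, y^G_+ \circ \Phi^G_T) \circ \sigma
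\]
converges uniformly on $B$ to the identity. For $G$ close to $H$, the map $\on{Id} - f_G$ therefore sends $B$ to itself. By Brouwer's theorem it has a fixed point, which is a zero of $f_G$.

Let $q$ be the image of this zero under $\sigma$. Then $G$ vanishes along the orbit of $q$, and in the notation of Lemma \ref{lem:traps_persist} we have $q \in S^G_-$ and $\Phi^G_T(q) \in S^G_+$. By that lemma, $RG$ is negative at $\Phi^G_t(q)$ for $t \le 0$ and positive for $t \ge T$. So the orbit of $q$ is retrograde.
\end{proof}

\section{Construction Of A Transverse Connection} \label{sec:construction}

In this section we fix $n \ge 2$ and prove Theorem \ref{thm:existence}. After two remarks on cosphere bundles, we write down a vector field with an attractor and a saddle, and check that each lifts to a trap.

\subsection{Cosphere Bundles} Let $SM$ be the space of rays in the cotangent bundle of a manifold $M$. It carries the cooriented contact structure defined by the tautological form $\lambda = p \cdot dq$.

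\begin{lemma}[Embedding] \label{lem:embedding} If $M$ is diffeomorphic to an open subset of $\R^{n+1}$, then $SM$ is contactomorphic to an open subset of the standard $S^{2n+1}$.
\end{lemma}

\begin{proof} It suffices to treat $S\R^{n+1}$, which is the cylinder $\{|p| = 1\} \subset \R^{n+1}_q \times \R^{n+1}_p$ with the form $p \cdot dq$. Let $\beta = p \cdot dq - q \cdot dp$. The map $(q,p) \mapsto (q + (p \cdot q)p,\,p)$ is a diffeomorphism of the cylinder. Since $p \cdot dp = 0$ there, it pulls $\beta$ back to $\beta + d(p \cdot q) = 2p \cdot dq$. Radial projection then embeds the cylinder in the unit sphere, and pulls the standard contact form $\beta|_{S^{2n+1}}$ back to a positive multiple of $\beta$.
\end{proof}

For a vector field $W$ on $M$, let $p_W:T^*M \to \R$ be the function $p \mapsto p(W)$. The local flow $\phi_t$ of $W$ acts on covectors by $p \mapsto p \circ (d\phi_t)^{-1}$. This action preserves $\lambda$ and commutes with scaling, so its generator $\widehat{W}$ descends to a contact vector field on $SM$, which we call the \emph{lift} of $W$.

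\begin{lemma}[Lifts] \label{lem:lifts} Let $X$ be the lift of $W$. Let $U$ and $E$ be vector fields on an open subset of $M$, with $[W,E] = \nu E$ for a function $\nu$. On $\{p_U > 0\} \subset SM$, use the contact form $\lambda/p_U$ and set $y = p_E/p_U$. Then $X = X_H$, where
\[
H = \frac{p_W}{p_U}, \qquad RH = -\frac{p_{[W,U]}}{p_U}, \qquad Xy = (\nu + RH)\,y.
\]
\end{lemma}

\begin{proof} The first formula holds since $\lambda(\widehat{W}) = p_W$. Differentiating the action on covectors gives $\widehat{W}p_U = p_{[W,U]}$ and $\widehat{W}p_E = p_{[W,E]} = \nu p_E$. Since $\mathcal{L}_{\widehat{W}}\lambda = 0$, the quotient rule gives
\[
\mathcal{L}_X(\lambda/p_U) = -\frac{p_{[W,U]}}{p_U}\cdot(\lambda/p_U) \qquad\text{and}\qquad Xy = \Big(\nu - \frac{p_{[W,U]}}{p_U}\Big)y.
\]
Now compare with the last equation in \eqref{eq:hamiltonian}.
\end{proof}

\subsection{The Attractor} Let $A = \left(\begin{smallmatrix} 2 & 1 \\ 1 & 1\end{smallmatrix}\right)$ act on $T^2 = \R^2/\Z^2$. Choose linear coordinates $(\eta,\zeta)$ on $\R^2$ in which $A(\eta,\zeta) = (e^{-\ell}\eta,e^{\ell}\zeta)$ with $\ell > 0$. Form the mapping torus
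\[
M_A = (T^2 \times \R)\big/\big((q,t) \sim (Aq,t-\ell)\big)
\]
and let $\Gamma \subset M_A$ be the circle $\{q = 0\}$. We use the classical fact that the figure-eight knot is fibered, with a once-punctured torus as fiber and with monodromy $A$.

\begin{thm}[{\cite[Ch.\ 5]{BZ}, \cite{BW}}] \label{thm:figure_eight} The manifold $M_A \setminus \Gamma$ is diffeomorphic to the complement of the figure-eight knot in $S^3$.
\end{thm}

\noindent In particular, the following manifold is diffeomorphic to an open subset of $\R^{n+1}$:
\[
M = (M_A \setminus \Gamma) \times \R^{n-2}.
\]
We write $w = (w_2,\dots,w_{n-1})$ for the coordinates on the second factor, which is a point if $n = 2$.

\begin{construction}[DA Flow] \label{con:attractor} The vector fields $\partial_t$, $E_1 = e^t\partial_\eta$ and $U = e^{-t}\partial_\zeta$ descend to a frame on $M_A$, with
\[
[\partial_t,E_1] = E_1, \qquad [\partial_t,U] = -U, \qquad [E_1,U] = 0.
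\]
Near $\Gamma$, the functions $u = e^t\zeta$ and $v = e^{-t}\eta$ are well defined. They are the disk coordinates of a tubular neighborhood $\{r < 3\epsilon\}$ of $\Gamma$, where $r = u^2 + v^2$ and $\epsilon > 0$ is small. They satisfy
\[
\partial_tu = u, \qquad \partial_tv = -v, \qquad E_1u = 0, \qquad E_1v = 1.
\]
Choose a smooth non-increasing function $\chi$ with $\chi = 1$ on $[0,\epsilon]$ and $\chi = 0$ on $[2\epsilon,\infty)$. Also choose a smooth function $g$ with $g(0) = 2$, $g' < 0$ on $[0,\epsilon)$ and $g = 0$ on $[\epsilon,\infty)$. Extend $b = \frac{3}{2}v\chi(r)$ and $g(r)$ by zero to $M_A$. On $M_A \times \R^{n-2}$, set $E_i = \partial_{w_i}$ for $2 \le i \le n-1$, and define
\[
V = \partial_t + bE_1 - \sum_{i=2}^{n-1} w_iE_i, \qquad \rho = g(r) + |w|^2 - 1, \qquad P = \{\rho \le 0\}.
\]
\end{construction}

\begin{lemma}[Properties Of $V$] \label{lem:attractor} The objects in Construction \ref{con:attractor} have the following properties.
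\begin{enumerate}[label=(\alph*)]
\item $P$ is a compact subset of $M$, and $V\rho < 0$ on the non-empty hypersurface $\partial P = \{\rho = 0\}$.
\item $[V,U] = -U - (Ub)E_1$, and $[V,E_i] = \nu_iE_i$ for functions $\nu_i \ge -\frac{1}{2}$.
\item For any local branch of $\zeta$, the fields $V,E_1,\dots,E_{n-1}$ are a basis of $\ker d\zeta$, and $d\zeta(U) > 0$.
\end{enumerate}
\end{lemma}

\begin{proof} The set $P$ is closed in $M_A \times \{|w| \le 1\}$, and it misses $\Gamma \times \R^{n-2}$, where $\rho \ge 1$. The function $\rho$ takes both signs, so it has zeros. On $\{r \le \epsilon\}$ we have $Vu = u$ and $Vv = \frac{1}{2}v$. Thus
\[
V\rho = g'(r)(2u^2 + v^2) - 2|w|^2,
\]
where the first term is zero outside $\{r < \epsilon\}$. This is negative if $w \ne 0$. If $w = 0$ and $\rho = 0$, then $g(r) = 1$, so $0 < r < \epsilon$ and it is again negative. This proves (a).

The bracket relations give the formulas in (b), with $\nu_i = 1$ for $i \ge 2$ and
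\[
\nu_1 = 1 - E_1b = 1 - \tfrac{3}{2}\big(\chi(r) + 2v^2\chi'(r)\big) \ge -\tfrac{1}{2}.
\]
Part (c) is immediate from the definitions.
\end{proof}

\begin{remark} The constant $\frac{3}{2}$ could be any number in $(1,2)$. The lower bound makes $\Gamma$ repelling. The upper bound gives $\nu_1 > -1$, which is what Lemma \ref{lem:positive_trap} needs.
\end{remark}

\subsection{The Saddle} Next we insert a linear saddle just outside $P$, in coordinates chosen so that its unstable manifold is quadratically tangent to a level set of $\zeta$.

\begin{construction}[Saddle] \label{con:saddle} Fix a point of $\partial P$ and a local branch of $\zeta$, shifted by a constant so that it vanishes at this point. Since $V$ is transverse to $\partial P$ and $V\zeta = 0$, the restriction of $\zeta$ to $\partial P$ is a submersion. Complete it to coordinates $(x,\zeta)$ on $\partial P$ centered at the point, with $x \in \R^{n-1}$, and extend these along the flow of $V$. This gives a chart $(s,x,\zeta)$ of $M$ in which
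\[
V = \partial_s \qquad\text{and}\qquad P = \{s \ge 0\}.
\]
From now on we use the coordinates $(s,x,z)$ on this chart, where
\[
z = \zeta + \tfrac{1}{2}|x|^2.
\]
We still have $V = \partial_s$. Fix $\delta > 0$ such that the chart contains the arc $I = \{|s| \le \delta, \ x = 0, \ z = 0\}$. Choose a bump function $\kappa:M \to [0,1]$ that equals $1$ on an open neighborhood $D$ of $(-\delta,0,0)$ and has compact support in the part of the chart where $s < 0$. Define
\[
W = (1-\kappa)V + \kappa Z, \qquad\text{where}\qquad Z = (s+\delta)\partial_s + \sum_{j=1}^{n-1} x_j\partial_{x_j} - z\partial_z.
\]
Let $X$ be the lift of $W$ to $SM$. Let $L \subset SM$ consist of the rays spanned by $dz$ at the points of the hyperplane $\{z = 0\}$ in the chart, and let $\widehat{I} \subset L$ be the arc lying over $I$.
\end{construction}

Both $V$ and $Z$ are tangent to $\{z = 0\}$, and both are positive multiples of $\partial_s$ along $I \cap \{s > -\delta\}$. The same is therefore true of $W$. The local flow of $W$ preserves the cooriented hyperplane $\{z = 0\}$, and so
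\begin{equation} \label{eq:invariance}
X \text{ is tangent to $L$ and to $\widehat{I}$}, \qquad\text{and}\qquad Xs > 0 \ \text{ on }\widehat{I} \cap \{s > -\delta\}.
\end{equation}

\subsection{The Two Traps} We now lift the attractor and the saddle. Functions on $M$ are pulled back to $SM$ without change of notation.

Let $O_+$ be the part of $\{p_U > 0\}$ lying over $M \setminus \on{supp}\kappa$. The latter set contains $P$, and $W = V$ on it. On $O_+$, define
\[
\alpha_+ = \lambda/p_U, \qquad \rho_+ = \rho, \qquad y_+ = (y_1,\dots,y_{n-1}) \ \text{ with } \ y_i = p_{E_i}/p_U.
\]

\begin{lemma}[Positive Trap] \label{lem:positive_trap} With respect to $\alpha_+$, the triple $(O_+,\rho_+,y_+)$ is a trap for $H = \alpha_+(X)$. Its core $S_+$ consists of the rays spanned by $d\zeta$ over $P$.
\end{lemma}

\begin{proof} We have $H = p_V/p_U$. By Lemma \ref{lem:attractor}(c), the equations $H = 0$ and $y_+ = 0$ single out the ray of $d\zeta$ in each fiber of $O_+$. So $S_+$ is as described. It is a continuous section over $P$, hence compact. By Lemmas \ref{lem:lifts} and \ref{lem:attractor}(b),
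\[
RH = 1 + (Ub)y_1 \qquad\text{and}\qquad Xy_i = (\nu_i + RH)\,y_i.
\]
On $S_+$ we thus have $RH = 1$ and $\nu_i + RH \ge \frac{1}{2}$. Finally, $X\rho_+ = V\rho < 0$ where $\rho_+ = 0$.
\end{proof}

Let $O_-$ be the part of $\{p_{\partial_z} > 0\}$ lying over $D$, where $W = Z$. Fix $\tau > 0$ so small that the coordinate ball of radius $2\tau$ about $(-\delta,0,0)$ lies in $D$. On $O_-$, define
\[
\alpha_- = \lambda/p_{\partial_z}, \qquad \rho_- = (s+\delta)^2 + |x|^2 - \tau^2, \qquad y_- = (p_{\partial_s},p_{\partial_{x_1}},\dots,p_{\partial_{x_{n-1}}})/p_{\partial_z}.
\]

\begin{lemma}[Negative Trap] \label{lem:negative_trap} Let $H = \alpha_-(X)$. Then $(H,y_-)$ is a submersion on $O_-$ with zero set $L \cap O_-$. With respect to $\alpha_-$, the triple $(O_-,\rho_-,y_-)$ is a trap for $-H$.
\end{lemma}

\begin{proof} In the coordinates $(s,x,z,y_-)$ on $O_-$, we have $H = (s+\delta,x) \cdot y_- - z$. This proves the first claim, and shows that the core $S_-$ is a closed $n$-disk in $L$. We also have
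\[
[Z,\partial_z] = \partial_z, \qquad [Z,\partial_s] = -\partial_s, \qquad [Z,\partial_{x_j}] = -\partial_{x_j}.
\]
So Lemma \ref{lem:lifts} gives $RH = -1$ and $Xy_- = -2y_-$. Moreover, $X\rho_- = 2\tau^2$ where $\rho_- = 0$. These are the three conditions of Definition \ref{def:trap} for $-H$, whose vector field is $-X$.
\end{proof}

\subsection{Proof Of Theorem \ref{thm:existence}} We finish by moving the construction to the sphere and checking transversality.

\begin{proof} {\bf Step 1: The Hamiltonian.} By Theorem \ref{thm:figure_eight} and Lemma \ref{lem:embedding}, we may regard $SM$ as an open subset of $S^{2n+1}$. The cores $S_+$ and $S_-$ are compact, and they lie over the disjoint sets $P$ and $D$. A partition of unity gives a contact form $\alpha$ for the standard contact structure that equals $\alpha_\pm$ near $S_\pm$.

Let $H:S^{2n+1} \to \R$ be any smooth function that equals $\alpha(X)$ near the compact set $S_- \cup \widehat{I} \cup S_+$. Then $X_H = X$ near this set. After shrinking $O_\pm$ to small neighborhoods of $S_\pm$, which does not change the cores, Lemmas \ref{lem:positive_trap} and \ref{lem:negative_trap} provide traps for $\pm H$ with respect to $\alpha$.

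\vspace{3pt}

\noindent{\bf Step 2: The Connection.} Let $a$ and $a'$ be the points of $\widehat{I}$ with $s = -\delta + \tau/2$ and $s = \delta$, respectively. By \eqref{eq:invariance}, we have $a' = \Phi^H_T(a)$ for some $T > 0$. The point $a$ lies in $S_- \cap \{\rho_- < 0\}$. The point $a'$ lies over $P \setminus \partial P$, and $dz = d\zeta$ along $I$. So $a'$ lies in $S_+ \cap \{\rho_+ < 0\}$.

\vspace{3pt}

\noindent{\bf Step 3: Transversality.} By Lemma \ref{lem:negative_trap}, the differential of $(H,y_-)$ at $a$ is surjective with kernel $T_aL$. By \eqref{eq:invariance}, the differential of $\Phi^H_T$ maps $T_aL$ onto $T_{a'}L$. To show that $F = (H,y_-,y_+ \circ \Phi^H_T)$ is a submersion at $a$, it therefore suffices to show that $y_+|_L$ is a submersion at $a'$.

Use $(s,x)$ as coordinates on $L$. Since $dz = d\zeta + \sum_j x_j\,dx_j$ and $d\zeta(E_i) = 0$, near $a'$ we have
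\[
y_i|_L = \frac{dz(E_i)}{dz(U)} = \sum_j x_j\,\frac{dx_j(E_i)}{dz(U)}, \qquad\text{and so}\qquad \frac{\partial (y_i|_L)}{\partial x_j}(a') = \frac{dx_j(E_i)}{d\zeta(U)}.
\]
This square matrix is invertible. Indeed, a linear combination of the $E_i$ is always annihilated by $d\zeta$. If it is also annihilated by every $dx_j$, then it is a multiple of $\partial_s = V$, and so its coefficients vanish by Lemma \ref{lem:attractor}(c). Hence $H$ has a transverse connection.
\end{proof}

\end{document}
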